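\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\vep}{\varepsilon}
\newcommand{\con}{\subseteq}
\newcommand{\rest}{\upharpoonright}
\newcommand{\pep}{\textup{(PEP)}}
\newcommand{\sarpp}{\textup{(SARP$^+$)}}
\DeclareMathOperator{\age}{Age}
\DeclareMathOperator{\ball}{Ball}
\DeclareMathOperator{\iso}{Iso}
\DeclareMathOperator{\Emb}{Emb}

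\begin{document}

\title{The non-reflexive Fra\"iss\'e Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $L_1[0,1]$ and the Gurarij space are the only separable Fra\"iss\'e Banach spaces over $\R$ that are not reflexive, and that homogeneity in dimension two is enough for this conclusion. This settles the non-reflexive case of a conjecture of Ferenczi, Lopez-Abad, Mbombo and Todorcevic, and it determines the closed hereditary amalgamation classes of finite dimensional normed spaces that are not uniformly convex.
\end{abstract}

\maketitle

\section*{Introduction}

A Banach space $E$ is \emph{Fra\"iss\'e} when any two almost isometric embeddings of a finite dimensional space into $E$ can be almost matched by a linear isometry of $E$, with an error that depends only on the dimension and on the distortion. V. Ferenczi, J. Lopez-Abad, B. Mbombo and S. Todorcevic introduced these spaces in \cite{FLMT}. They are a multidimensional counterpart of the transitive spaces in Mazur's rotation problem (see \cite{CFR}), and they govern the Ramsey theory of normed spaces. Indeed, D. Barto\v sov\'a, J. Lopez-Abad, M. Lupini and B. Mbombo proved in \cite{BLLM} that compact colorings of matrices and Grassmannians have canonical factorizations whenever the underlying norm has the \emph{steady approximate Ramsey property}, and that for full rank matrices this condition is necessary. That property implies amalgamation, and the factors are orbit spaces of the Fra\"iss\'e limit. The scope of the theory therefore depends on which Fra\"iss\'e spaces exist.

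The known separable infinite dimensional examples are the Gurarij space $\G$ and the Lebesgue spaces $L_p[0,1]$ for $1\le p<\infty$, $p\neq4,6,8,\dots$. It is conjectured that there are no others (\cite[Problem 2.9]{FLMT}; see also \cite{FL,CRD,RF}). It was shown in \cite[Proposition 2.13]{FLMT} that $\G$ is the only one without finite cotype, and the theory of envelopes of \cite{FL} gives information on the reflexive ones. On the other hand, weaker forms of homogeneity do have further examples, among Bochner spaces \cite{CRD} and Orlicz spaces \cite{RF}. To our knowledge, it was open whether a Fra\"iss\'e space of non-trivial type must be reflexive, and even whether $L_1[0,1]$ has a second Fra\"iss\'e norm. In this paper we prove the conjecture for all non-reflexive real spaces.

\begin{theorem*}
A separable real Fra\"iss\'e Banach space is isometric to $L_1[0,1]$, or isometric to $\G$, or it is uniformly convex and uniformly smooth.
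\end{theorem*}

No Ramsey or dynamical hypothesis is made. In fact we use much less than the Fra\"iss\'e property: we only need to move one point at a time over subspaces of dimension at most two. So, for non-reflexive spaces, homogeneity on planes implies homogeneity in all dimensions, the Ramsey property, and the extreme amenability of the isometry group. It also follows that normed spaces have no analogue of the Henson graphs, since a closed hereditary amalgamation class that contains $\ell_\infty^3$ contains every finite dimensional space. We do not settle the conjecture for uniformly convex spaces, and our method does not apply to complex scalars.

The proof starts from the fact that a non-reflexive space contains, for every $n$, vectors that behave like the unit basis of $\ell_1^n$ on the sequences with one change of sign \cite{Ja,SS}. Every plane almost embeds into such a configuration. By homogeneity, any two vectors of $E$ then split as if they were functions in $L_1$. After that, everything is decided by one inequality between four vectors. If it holds, the splittings define a lattice order and $E$ is an $L_1$-space. If it fails once, homogeneity carries the failure to every hexagonal plane of $E$. This forces a Helly property for the splittings, and from it we deduce that $E^*$ is an $L_1$-space. The language that we use is classical: the order on vectors comes from Alfsen and Effros \cite{AE}, and its relation with intersections of balls and with maximal faces comes from Hanner \cite{Ha}, Lindenstrauss \cite{L64} and Lima \cite{Li}.

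The paper is organized as follows. In the first section we introduce the planar extension property, we state the main result (Theorem \ref{main}), and we derive its consequences. The second section is devoted to the splitting of vectors in non-reflexive spaces (Proposition \ref{enough}). In the third section we study the two sides of the dichotomy (Theorems \ref{lattice} and \ref{predual}) and we complete the proof.

\section{Fra\"iss\'e spaces and their planes}

All normed spaces are real, and a \emph{plane} is a normed space of dimension two. We write $\ball(X)$ for the closed unit ball of $X$, $\age(E)$ for the class of finite dimensional subspaces of $E$, and $\iso(E)$ for the group of surjective linear isometries of $E$. For $\delta\ge0$, let $\Emb_\delta(X,E)$ be the set of linear maps $\gamma:X\to E$ with $(1+\delta)^{-1}\|x\|\le\|\gamma x\|\le(1+\delta)\|x\|$ for all $x$, and let $\Emb(X,E):=\Emb_0(X,E)$.

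Following \cite{FLMT}, $E$ is \emph{weak Fra\"iss\'e} when for every $X\in\age(E)$ and $\vep>0$ there is $\delta>0$ such that for all $\gamma,\eta\in\Emb_\delta(X,E)$ some $g\in\iso(E)$ satisfies $\|g\circ\gamma-\eta\|\le\vep$. It is \emph{Fra\"iss\'e} when $\delta$ depends only on $\vep$ and $\dim X$. The \emph{Gurarij space} $\G$ is the separable Banach space, unique up to isometry \cite{Lu76}, with the following property: if $X\con Y$ are finite dimensional and $\vep>0$, then every element of $\Emb(X,\G)$ extends to an element of $\Emb_\vep(Y,\G)$. It contains an isometric copy of every separable Banach space. Both $\G$ and $L_1[0,1]$ are Fra\"iss\'e \cite{FLMT}.

\begin{definition}[Planar extension property]
A Banach space $E$ has the \pep{} when for every $X\con E$ of dimension at most two, every $\vep>0$ and every $\lambda\ge1$ there is $\delta>0$ with the following property. For all $\gamma,\eta\in\Emb_\delta(X,E)$ and all $w\in\lambda\ball(E)$ there is $w'\in E$ such that
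\[
\big|\,\|\eta x-w'\|-\|\gamma x-w\|\,\big|\le\vep\qquad\text{for every }x\in\lambda\ball(X).
\]
\end{definition}

The case $x=0$ says that $\|w'\|$ is within $\vep$ of $\|w\|$. Every weak Fra\"iss\'e space has the \pep: take $w':=gw$, where $\|g\circ\gamma-\eta\|\le\vep/\lambda$.

\subsection{The statements}
The inequality that separates the two non-reflexive cases is
\begin{equation}\label{star}\tag{$*$}
\sum_{j=1}^3\|x_j\|\le\|z\|+\sum_{j=1}^3\|x_j-z\|\qquad\text{for all }z,x_1,x_2,x_3\text{ with }x_1+x_2+x_3=0.
\end{equation}
It holds in $\R$. Indeed, $x_jz\le0$ for some $j$; then $|x_j-z|=|x_j|+|z|$, and each of the other two terms loses at most $|z|$. By integration, it holds in $L_1$. It fails in $\ell_\infty^3$, for $z=(\frac12,\frac12,\frac12)$ and the three permutations of $(2,-1,-1)$.

\begin{theorem}[Classification]\label{main}
Let $E$ be a separable Banach space with the \pep.
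\begin{enumerate}[a)]
\item If $E$ is reflexive, then it is uniformly convex and uniformly smooth.
\item If $E$ is not reflexive and satisfies \eqref{star}, then it is isometric to $L_1[0,1]$.
\item If $E$ is not reflexive and does not satisfy \eqref{star}, then it is isometric to $\G$.
\end{enumerate}
\end{theorem}

Part {\it a)} is a known argument for almost transitive spaces (see \cite{Fi,CFR}). The content of the theorem is in {\it b)} and {\it c)}. The isometry groups of $L_1[0,1]$ and of $\G$ are extremely amenable, by \cite{GP} and \cite{BLLM2}, so we obtain the following.

\begin{corollary}
For a separable non-reflexive Banach space $E$ the following are equivalent.
\begin{enumerate}[i)]
\item $E$ has the \pep.
\item $E$ is weak Fra\"iss\'e.
\item $E$ is Fra\"iss\'e.
\item $E$ is isometric to $L_1[0,1]$ or to $\G$.
\end{enumerate}
When they hold, $\iso(E)$ is extremely amenable. \qed
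\end{corollary}

In particular, every Fra\"iss\'e renorming of $L_1[0,1]$ is isometric to $L_1[0,1]$, and $c_0$, $\ell_1$ and the James space have no Fra\"iss\'e renorming.

A class $\mathcal G$ of finite dimensional normed spaces containing $\{0\}$ is an \emph{amalgamation class} when for all $k$ and $\vep>0$ there is $\delta>0$ with the following property. If $X,Y,Z\in\mathcal G$, $\dim X=k$, $\gamma\in\Emb_\delta(X,Y)$ and $\eta\in\Emb_\delta(X,Z)$, then $Y$ and $Z$ have isometric embeddings $i$ and $j$ into a member of $\mathcal G$ with $\|i\circ\gamma-j\circ\eta\|\le\vep$. By the Fra\"iss\'e correspondence \cite[\S2]{FLMT}, the Banach--Mazur closure of a hereditary amalgamation class is the age of a separable Fra\"iss\'e space. The ages of $L_1[0,1]$ and $\G$ have the steady approximate Ramsey property \sarpp{} (see \cite[\S3]{BLLM}). Hence Theorem \ref{main} gives the next result.

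\begin{corollary}[Amalgamation classes]
Let $\mathcal G$ be a hereditary amalgamation class. Then one of the following holds.
\begin{enumerate}[a)]
\item The members of $\mathcal G$ are uniformly convex and uniformly smooth with common moduli.
\item The Banach--Mazur closure of $\mathcal G$ is $\age(L_1[0,1])$.
\item The Banach--Mazur closure of $\mathcal G$ is the class of all finite dimensional normed spaces.
\end{enumerate}
In cases {\it b)} and {\it c)} the closure of $\mathcal G$ has the \sarpp. If $\ell_1^2\in\mathcal G$, then {\it b)} or {\it c)} holds, and if $\ell_\infty^3\in\mathcal G$, then {\it c)} holds. \qed
\end{corollary}

This applies to the setting of \cite{BLLM}. Let $\mathtt m$ be a norm on the space $\R^\infty$ of eventually zero sequences. If its age is an amalgamation class and its completion is not superreflexive, then $\mathtt m$ has the same Fra\"iss\'e limit as the $1$-norm or as the $\sup$-norm.

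Finally, the definition of the Gurarij space only needs to be checked in dimension three.

\begin{corollary}
Let $E$ be a separable Banach space. Suppose that whenever $X\con Y$, $\dim X\le2$, $\dim Y\le3$ and $\vep>0$, every element of $\Emb(X,E)$ extends to an element of $\Emb_\vep(Y,E)$. Then $E$ is isometric to $\G$.
\end{corollary}

\begin{proof}
We may assume that $E\con\G$. Given $\gamma,\eta$ and $w$ as in the definition of the \pep, we first find a witness $w''\in\G$. An almost isometric extension to $\eta X+\R w''$ of the inclusion $\eta X\con E$ then moves $w''$ into $E$. So $E$ has the \pep. Taking $X=\{0\}$ we see that $E$ contains almost isometric copies of $\ell_\infty^3$. Hence $E$ is not uniformly convex and does not satisfy \eqref{star}.
\end{proof}

\begin{remark}
Dimension two cannot be replaced by dimension one in Theorem \ref{main}, because every separable Banach space embeds isometrically into a separable almost transitive one \cite{Lu79}. Nor can the \pep{} be replaced by the guarded Fra\"iss\'e property of \cite{CRD}, which holds for the non-reflexive spaces $L_p(L_1)$, $1<p<\infty$.
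\end{remark}

\section{Pieces of vectors}

\subsection{The order}
Let $E$ be a Banach space. For $u,x\in E$ we set
\[
\Delta(u,x):=\tfrac12\big(\|u\|+\|x-u\|-\|x\|\big)\ge0,\qquad D(x):=\{f\in\ball(E^*):f(x)=\|x\|\}.
\]

\begin{definition}[Pieces]
We say that $u$ is a \emph{piece} of $x$, and we write $u\preceq x$, when $\Delta(u,x)=0$. Finitely many vectors \emph{meet} when they have a common non-zero piece.
\end{definition}

In $L_1$, $u\preceq x$ means that $u$ lies between $0$ and $x$ almost everywhere. We use the following facts freely.

\begin{proposition}\label{basic}
\begin{enumerate}[a)]
\item $\Delta$ is continuous, positively homogeneous and convex in its first variable, and $\Delta(u,x)\le\Delta(u,z)+\Delta(z,x)$. Hence $\preceq$ is closed and transitive, and the pieces of $x$ form a convex set containing $0$.
\item If $u\preceq x$ and $f\in\ball(E^*)$, then $\|u\|-f(u)\le\|x\|-f(x)$. In particular, $D(x)\con D(u)$.
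\item $\|x+y\|=\|x\|+\|y\|$ if and only if $D(x)\cap D(y)\neq\emptyset$. In that case $\|sx+ty\|=s\|x\|+t\|y\|$ for all $s,t\ge0$.
\item If $x\neq0$, then $\lim_{t\to0^+}\Delta(tz,x)/t=\frac12\big(\|z\|-\min_{f\in D(x)}f(z)\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it a)}: The inequality is $\|x-u\|\le\|z-u\|+\|x-z\|$, and the rest is clear. {\it b)}: If $u\preceq x$, then $\|x\|-f(x)$ is the sum of the non-negative numbers $\|u\|-f(u)$ and $\|x-u\|-f(x-u)$. {\it c)}: Consider a functional in $D(x+y)$. {\it d)} is the usual formula for the one-sided derivative of a norm.
\end{proof}

\begin{definition}
$E$ has \emph{enough pieces} when for all $x,y\in E$ and $\vep>0$ there is a common piece $u$ of $x$ and $y$ such that $\|x-u\|\le\Delta(x,y)+\vep$.
\end{definition}

This is a form of the 3.2 intersection property of \cite{Ha,L64,Li}. It turns the exact condition of meeting into an open one.

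\begin{lemma}\label{meet}
Suppose that $E$ has enough pieces.
\begin{enumerate}[a)]
\item If $\sum_{j=1}^m\Delta(z,x_j)<\|z\|$ for some $z$, then $x_1,\dots,x_m$ meet.
\item If $\|x-y\|<\|x\|+\|y\|$, then $x$ and $y$ meet.
\item If $x_1,x_2,x_3$ are non-zero and $\sum_{j=1}^3\min_{f\in D(x_j)}f(z)>\|z\|$ for some $z$, then they meet.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it a)}: Fix $\vep>0$ and set $z_0:=z$. Choose inductively a common piece $z_j$ of $z_{j-1}$ and $x_j$ with
\[
\|z_{j-1}-z_j\|\le\Delta(z_{j-1},x_j)+\vep\le\Delta(z,x_j)+\vep,
\]
where the second inequality holds because $z_{j-1}\preceq z$. Then $z_m$ is a piece of every $x_j$, and $\|z-z_m\|<\|z\|$ if $\vep$ is small. {\it b)}: The hypothesis says that $\Delta(x,y)<\|x\|$, so {\it a)} applies with $z=x$. {\it c)}: By Proposition \ref{basic} {\it d)}, $\sum_j\Delta(tz,x_j)<\|tz\|$ for small $t>0$.
\end{proof}

\subsection{Planes in non-reflexive spaces}
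We call $a\in\ell_1^n$ \emph{simple} when it changes sign at most once, that is, when there are $0\le k\le n$ and $\sigma=\pm1$ such that $\sigma a_i\ge0$ for $i\le k$ and $\sigma a_i\le0$ for $i>k$. Both parts of the next lemma are classical.

\begin{lemma}\label{models}
\begin{enumerate}[a)]
\item Let $E$ be non-reflexive. For every $n$ and $0<\kappa<1$ there is a linear contraction $V:\ell_1^n\to E$ such that $\|Va\|\ge(1-\kappa)\|a\|_1$ for every simple $a$.
\item Let $X$ be a plane, $A\con X\setminus\{0\}$ a finite set, and $0<\rho<1$. There are $n$ and a linear map $\xi=(\xi_i)_{i\le n}:X\to\ell_1^n$ such that, for every $x\in X$, $\xi x$ is simple and $(1-\rho)\|x\|\le\|\xi x\|_1\le\|x\|$, and such that $\xi_i(x)\neq0$ for all $x\in A$ and $i\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it a)}: By the theorem of James and of Sch\"affer and Sundaresan \cite{Ja,SS}, there are $v_1,\dots,v_n\in\ball(E)$ such that $\|\sum_{i\le k}v_i-\sum_{i>k}v_i\|\ge n-\kappa$ for every $0\le k\le n$. A functional norming the $k^{\rm th}$ of these sums is at least $1-\kappa$ on $v_i$ for $i\le k$, and on $-v_i$ for $i>k$. So $Va:=\sum_ia_iv_i$ works.

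{\it b)}: Choose a centrally symmetric convex polygon $P$ with $(1-\rho)\ball(X^*)\con P\con\ball(X^*)$, none of whose edge vectors vanishes at a point of $A$. Let $2\xi_1,\dots,2\xi_n$ be the consecutive edge vectors of one half of its boundary. Then $P=\sum_i[-\xi_i,\xi_i]$, so $\|\xi x\|_1=\max_{f\in P}f(x)$. The $\xi_i$ lie in an open half-plane and are ordered by their angle, so $\xi x$ is simple.
\end{proof}

Observe that $V\circ\xi\in\Emb_\delta(X,E)$ as soon as $(1-\kappa)(1-\rho)\ge(1+\delta)^{-1}$.

\begin{proposition}\label{enough}
A non-reflexive Banach space $E$ with the \pep{} has enough pieces.
\end{proposition}

\begin{proof}
We first prove an approximate version.

\begin{claim}
For all $x,y\in E$ and $\vep>0$ there is $u\in E$ such that $\Delta(u,x)\le\vep$, $\Delta(u,y)\le\vep$ and $\|x-u\|\le\Delta(x,y)+\vep$.
\end{claim}

\begin{proof}[Proof of Claim:]
It suffices to find $u$ with
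\begin{equation}\label{median}
\begin{gathered}
\|u\|+\|x-u\|\le\|x\|+\vep,\qquad\|u\|+\|y-u\|\le\|y\|+\vep,\\
\|x-u\|+\|y-u\|\le\|x-y\|+\vep.
\end{gathered}
\end{equation}
Indeed, the first two inequalities bound $\Delta(u,x)$ and $\Delta(u,y)$. Adding the first and the third, and using that $\|u\|+\|y-u\|\ge\|y\|$, we get $2\|x-u\|\le2\Delta(x,y)+2\vep$.

If $x$ and $y$ are linearly dependent, let $u$ be the middle one of the collinear points $0,x,y$. Otherwise, let $X$ be their span, and let $\delta$ be given by the \pep{} for $X$, $\vep/2$ and $\lambda:=\max\{1,\|x\|,\|y\|\}$. Choose $\xi$ and $V$ as in Lemma \ref{models} with $\gamma:=V\circ\xi\in\Emb_\delta(X,E)$. Let $a\in\ell_1^n$ be the coordinatewise median of $0$, $\xi x$ and $\xi y$. The vectors $a,\xi x,\xi y$ satisfy the three inequalities in \eqref{median} with $\vep=0$, and $\|Va\|\le\|x\|$. We apply the \pep{} to $\gamma$, the inclusion $X\con E$, and $w:=Va$. Since $V$ is a contraction, we obtain $u$ with
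\[
\|u\|\le\|a\|_1+\tfrac\vep2,\qquad\|x-u\|\le\|\xi x-a\|_1+\tfrac\vep2,\qquad\|y-u\|\le\|\xi y-a\|_1+\tfrac\vep2.
\]
We add these in pairs. Since $\xi$ is a contraction, we get \eqref{median}.
\end{proof}

Now fix $x,y$ and $\vep$, and choose $\vep_k>0$, $k\ge0$, with $3\sum_k\vep_k\le\vep$; set $\vep_{-1}:=0$. Let $y_k:=y$ for even $k$ and $y_k:=x$ for odd $k$. Starting with $u_0:=x$, let $u_{k+1}$ be given by the claim for $u_k$, $y_k$ and $\vep_k$. For $k\ge1$ we have
\[
\Delta(u_k,y_{k-1})\le\vep_{k-1},\qquad\Delta(u_k,y_k)\le\Delta(u_k,u_{k-1})+\Delta(u_{k-1},y_k)\le\vep_{k-1}+\vep_{k-2},
\]
because $y_1=u_0$, and $y_k=y_{k-2}$ for $k\ge2$. Since $\|u_k-u_{k+1}\|\le\Delta(u_k,y_k)+\vep_k$, it follows that $\sum_k\|u_k-u_{k+1}\|\le\Delta(x,y)+\vep$. The limit $u$ of $(u_k)_k$ is a piece of $x$ and of $y$, and $\|x-u\|\le\Delta(x,y)+\vep$.
\end{proof}

\section{The proofs: Lattices and intersections of balls}

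\subsection{When the inequality holds}
The next result does not use homogeneity.

\begin{theorem}\label{lattice}
A Banach space $E\neq\{0\}$ that has enough pieces and satisfies \eqref{star} is isometric to a space $L_1(\mu)$.
\end{theorem}

\begin{proof}
We first turn \eqref{star} into a supermodularity property of the norm.

\begin{claim}\label{super}
If $\|a+b\|=\|a\|+\|b\|$, then $\|y+a\|+\|y+b\|\le\|y\|+\|y+a+b\|$ for every $y\in E$.
\end{claim}

\begin{proof}[Proof of Claim:]
Fix an integer $N\ge1$ and set $z:=a/N$, so that $\|b+z\|=\|b\|+\|z\|$. Given $v\in E$, we apply \eqref{star} to $x_1:=b+z$, $x_2:=v$ and $x_3:=-v-b-z$. After cancelling $\|b\|+\|z\|$, we get
\[
\|v\|-\|v-z\|\le\|v+b+2z\|-\|v+b+z\|.
\]
We add these inequalities for $v=y+kz$, $k=1,\dots,N$. Both sides telescope, and we obtain $\|y+a\|-\|y\|\le\|y+a+b+2z\|-\|y+b+2z\|$. Now let $N\to\infty$.
\end{proof}

By Zorn's lemma there is a maximal convex cone $C\con E$ on which the norm is additive. The norm one vectors of $C$ form a convex set disjoint from the open unit ball. So there is $f\in\ball(E^*)$ that agrees with the norm on $C$. By maximality,
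\[
C=\{x\in E:f(x)=\|x\|\}.
\]
Hence $C$ is closed, $C\cap(-C)=\{0\}$, and every piece of an element of $C$ is in $C$. The following decomposition is familiar from spaces with the 3.2 intersection property \cite{L64,Li}.

\begin{claim}
Every $x\in E$ is of the form $x^+-x^-$ with $x^+,x^-\in C$ and $\|x\|=\|x^+\|+\|x^-\|$.
\end{claim}

\begin{proof}[Proof of Claim:]
Set $r_0:=x$. Given $r_k$, choose a piece $u_k\in C$ of $r_k$ whose norm is at least one half of the supremum of the norms of such pieces, and set $r_{k+1}:=r_k-u_k$. Then $r_{k+1}\preceq r_k$ and $\|r_k\|=\|u_k\|+\|r_{k+1}\|$. So $x^+:=\sum_ku_k$ converges absolutely and belongs to $C$. The vector $r:=x-x^+=\lim_kr_k$ is a piece of every $r_k$, and $\|x\|=\|x^+\|+\|r\|$.

A piece of $r$ that belongs to $C$ has norm at most $2\|u_k\|$ for every $k$, so it is zero. Therefore $r$ meets no element of $C$. By Lemma \ref{meet} {\it b)}, $\|c-tr\|=\|c\|+t\|r\|$ for all $c\in C$ and $t\ge0$. This means that the norm is additive on the cone generated by $C$ and $-r$. By maximality, $x^-:=-r\in C$.
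\end{proof}

We order $E$ by the cone $C$, and we check that $x^+$ is the least upper bound of $x$ and $0$. It is clearly an upper bound. Suppose that $c\in C$ and $c-x\in C$. Claim \ref{super}, for $a:=-x^+$, $b:=x^-$ and $y:=c$, gives
\[
\|c-x^+\|\le\|c\|+\|c-x\|-\|c+x^-\|=f(c)+f(c-x)-f(c+x^-)=f(c-x^+).
\]
So $c-x^+\in C$, as desired. Thus $E$ is a vector lattice, with $|x|=x^++x^-$ and $\|x\|=f(|x|)$. It is therefore a Banach lattice whose norm is additive on the positive cone. By Kakutani's theorem \cite{Ka}, it is isometric to some $L_1(\mu)$.
\end{proof}

\subsection{When the inequality fails}
Throughout this subsection $E$ is a non-reflexive Banach space that has the \pep{} and does not satisfy \eqref{star}. By Proposition \ref{enough}, it has enough pieces. We write
\[
\Theta(z;x_1,x_2,x_3):=\|z\|-\sum_{j=1}^3\Delta(z,x_j)=\frac12\Big(\sum_{j=1}^3\|x_j\|-\|z\|-\sum_{j=1}^3\|x_j-z\|\Big).
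\]
The failure of \eqref{star} means that $\Theta$ is positive for some $z$ and some triple with sum zero. By Lemma \ref{meet} {\it a)}, the vectors of that triple meet. We first move this phenomenon to a standard position.

Let $H:=\{t\in\ell_1^3:t_1+t_2+t_3=0\}$ be the hexagonal plane, and let
\[
h_1:=(-2,1,1),\qquad h_2:=(1,-2,1),\qquad h_3:=(1,1,-2).
\]
These vectors have norm $4$. Among three numbers with sum zero, two have the same weak sign and the third has the opposite one. In other words,
\begin{equation}\label{signs}
\text{for every $t\in H$ there are $j$ and $\sigma=\pm1$ with $\sigma t_j\le0$ and $\sigma t_i\ge0$ for $i\neq j$.}
\end{equation}

\begin{lemma}\label{hexagon}
For every $\iota\in\Emb(H,E)$, the vectors $\iota h_1,\iota h_2,\iota h_3$ meet.
\end{lemma}

\begin{proof}
Fix $z,x_1,x_2,x_3\in E$ with $x_1+x_2+x_3=0$ and $\theta:=\Theta(z;x_1,x_2,x_3)>0$. If $\{i,j,k\}=\{1,2,3\}$, then $\|x_k\|\le\|z\|+\|x_k-z\|$, and so
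\begin{equation}\label{close}
\|x_i-x_j\|\le\|x_i-z\|+\|x_j-z\|\le\|x_i\|+\|x_j\|-2\theta.
\end{equation}
Hence the $x_j$ are non-zero and no two of them point in opposite directions. Since their sum is zero, they span a plane $X$.

Let $\lambda\ge1$ bound the norms of $z,x_1,x_2,x_3$, and set $\vep:=\theta/10$. Let $0<\delta\le\vep/\lambda$ be given by the \pep{} for $X$, $\vep$ and $\lambda$. Fix $0<\rho<1$ with $(1-\rho)^2\ge(1+\delta)^{-1}$; in particular $\rho\le\delta$. Let $\xi:X\to\ell_1^n$ be given by Lemma \ref{models} {\it b)} for $\rho$ and $A:=\{x_1,x_2,x_3\}$.

\begin{claim}
There are $S\in\Emb(H,\ell_1^n)$ and $c>0$ such that $St$ is simple for every $t\in H$, and $c\,\xi x_j\preceq Sh_j$ in $\ell_1^n$ for $j=1,2,3$.
\end{claim}

\begin{proof}[Proof of Claim:]
For each $i\le n$ the numbers $\xi_i(x_1),\xi_i(x_2),\xi_i(x_3)$ are non-zero and have sum zero. So two of them have a common sign $\sigma_i$ and the third has sign $-\sigma_i$. Let $I_j$ be the set of $i$ for which the exceptional number is $\xi_i(x_j)$. The sets $I_1,I_2,I_3$ partition $\{1,\dots,n\}$, and none of them is empty. For instance, if $I_3=\emptyset$, then $\xi x_1$ and $\xi x_2$ have opposite signs in every coordinate, so
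\[
\|x_1-x_2\|\ge\|\xi x_1\|_1+\|\xi x_2\|_1\ge\|x_1\|+\|x_2\|-2\rho\lambda.
\]
This contradicts \eqref{close}, because $\rho\lambda\le\vep<\theta$.

Define $(St)_i:=\sigma_it_j/\#I_j$ for $i\in I_j$. Then $S$ is an isometric embedding. The vectors $Sh_j$ and $\xi x_j$ have the same non-zero sign in every coordinate, so $c\,\xi x_j\preceq Sh_j$ for all small $c>0$. Given $t\in H$, let $j$ and $\sigma$ be as in \eqref{signs}. Each coordinate of $\sigma St$ is zero or has the sign of the corresponding coordinate of $\xi x_j$. So $St$ is simple.
\end{proof}

Now let $0<\kappa\le\rho$ be arbitrary, and let $V:\ell_1^n\to E$ be given by Lemma \ref{models} {\it a)}. Note that $n$, $S$ and $c$ do not depend on $\kappa$. We have that $\gamma:=V\circ\xi\in\Emb_\delta(X,E)$. By the \pep{} there is $z'\in E$ such that $\|z'\|\le\|z\|+\vep$ and $\|\gamma x_j-z'\|\le\|x_j-z\|+\vep$ for each $j$. Also $\|\gamma x_j\|\ge\|x_j\|-\vep$, so
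\[
\Theta(z';\gamma x_1,\gamma x_2,\gamma x_3)\ge\theta-\tfrac72\vep\ge\tfrac\theta2.
\]
Set $\gamma':=V\circ S$ and $w:=cz'$. Then $(1-\kappa)\|t\|_1\le\|\gamma't\|\le\|t\|_1$ for all $t\in H$, and $\|w\|\le c(\lambda+\vep)$. Since $V$ is a contraction and $c\,\xi x_j\preceq Sh_j$,
\[
2\Delta(c\,\gamma x_j,\gamma'h_j)\le\|Sh_j\|_1-\|\gamma'h_j\|\le4\kappa.
\]
It follows that $\Delta(w,\gamma'h_j)\le c\,\Delta(z',\gamma x_j)+2\kappa$, and therefore
\[
\Theta(w;\gamma'h_1,\gamma'h_2,\gamma'h_3)\ge\tfrac{c\theta}2-6\kappa.
\]

Finally we use the \pep{} for the plane $\iota H$, with error $c\theta/10$ and bound $\max\{4,c(\lambda+\vep)\}$. When $\kappa$ is small enough it applies to $\gamma'\circ\iota^{-1}$, the inclusion $\iota H\con E$, and $w$. Since $\|\iota h_j\|\ge\|\gamma'h_j\|$, the resulting vector $w'$ satisfies
\[
\Theta(w';\iota h_1,\iota h_2,\iota h_3)\ge\tfrac{c\theta}2-6\kappa-\tfrac{c\theta}5.
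\]
This is positive for small $\kappa$, and we conclude by Lemma \ref{meet} {\it a)}.
\end{proof}

The next is the key step. A triple that violates it would span, through its pieces, an exact copy of $H$.

\begin{lemma}[Helly property]\label{helly}
If $y_1,\dots,y_m\in E$, $m\ge2$, meet pairwise, then they meet.
\end{lemma}

\begin{proof}
We start with $m=3$. Suppose towards a contradiction that $y_1,y_2,y_3$ meet pairwise but do not meet. For each $j$, let $v_j$ be a non-zero common piece of the two vectors $y_i$ with $i\neq j$, and set $e_j:=v_j/\|v_j\|$. Then
\begin{equation}\label{forced}
f(e_i)=1\qquad\text{whenever }f\in D(y_j)\text{ and }i\neq j.
\end{equation}
The vectors $v_j$ and $y_j$ do not meet, since a common piece of them is a piece of all three $y_i$. By Lemma \ref{meet} {\it b)}, $\|y_j-v_j\|=\|y_j\|+\|v_j\|$. So there is $f_j\in D(y_j)$ with $f_j(e_j)=-1$.

Define $\iota:H\to E$ by $\iota t:=\sum_it_ie_i$. This is a contraction. If $j$ and $\sigma$ are as in \eqref{signs} for $t$, then $\sigma f_j(\iota t)=\|t\|_1$. Hence $\iota\in\Emb(H,E)$. By Lemma \ref{hexagon}, the vectors $\iota h_j$ have a common piece $w\neq0$. Set
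\[
z:=e_1+e_2+e_3+\tfrac12w.
\]
Fix $j$ and an arbitrary $f\in D(y_j)$, and let $s:=f(e_j)$. By \eqref{forced}, $f(\iota h_j)=2-2s$. Since $w\preceq\iota h_j$, Proposition \ref{basic} {\it b)} gives $\|w\|-f(w)\le4-(2-2s)=2+2s$. Therefore
\[
f(z)\ge2+s+\tfrac12\big(\|w\|-2-2s\big)=1+\tfrac12\|w\|.
\]
Consequently,
\[
\sum_{j=1}^3\min_{f\in D(y_j)}f(z)\ge3+\tfrac32\|w\|>3+\tfrac12\|w\|\ge\|z\|.
\]
By Lemma \ref{meet} {\it c)}, $y_1,y_2,y_3$ meet, a contradiction.

For $m>3$ we use induction. For each $j\ge3$, let $v_j$ be a non-zero common piece of $y_1,y_2,y_j$, and let $u:=\frac1{m-2}\sum_{j\ge3}v_j$. By convexity, $u$ is a piece of $y_1$ and of $y_2$. A functional in $D(y_1)$ norms every $v_j$, so $v_j/(m-2)$ is a piece of $u$. It is also a piece of $y_j$. Hence $u,y_3,\dots,y_m$ meet pairwise. By the inductive hypothesis they have a common non-zero piece, and this is also a piece of $y_1$ and $y_2$.
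\end{proof}

\begin{theorem}\label{predual}
Every finite family of pairwise intersecting closed balls of $E$ has a common point. Consequently, $E^*$ is isometric to a space $L_1(\mu)$.
\end{theorem}

\begin{proof}
Let the balls have centers $c_j$ and radii $r_j$, so that $\|c_i-c_j\|\le r_i+r_j$. Define
\[
\varphi(y):=\max\big\{0,\ \max_j(\|c_j-y\|-r_j)\big\}.
\]
By Ekeland's variational principle \cite{Ek} there is $y\in E$ such that $\varphi(y')\ge\varphi(y)-\frac12\|y'-y\|$ for all $y'\in E$. We claim that $\varphi(y)=0$.

Otherwise, let $J$ be the set of $j$ with $\|c_j-y\|-r_j=\varphi(y)$, and set $y_j:=c_j-y$ for $j\in J$. These vectors are non-zero, and for distinct $i,j\in J$,
\[
\|y_i-y_j\|\le r_i+r_j<\|y_i\|+\|y_j\|.
\]
By Lemmas \ref{meet} {\it b)} and \ref{helly}, they have a common piece $u\neq0$. For $0\le t\le1$ and $j\in J$ we have $tu\preceq y_j$, that is, $\|c_j-(y+tu)\|=\|y_j\|-t\|u\|$. So $\varphi(y+tu)=\varphi(y)-t\|u\|$ for small $t>0$, which contradicts the choice of $y$.

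The last assertion is a theorem of Lindenstrauss \cite[Theorem 6.1]{L64}: the dual of a real Banach space is an $L_1$-space if and only if every four pairwise intersecting closed balls of the space have a common point.
\end{proof}

\subsection{The Gurarij space}
Among the separable preduals of $L_1$-spaces, $\G$ is characterized by the weak$^*$ density of the extreme points in the dual ball (see \cite{LOS,Lu78}). We check that planes are enough to detect this density, and we include the short argument that leads from it to $\G$.

\begin{proposition}\label{gurarij}
Let $E$ be a separable infinite dimensional Banach space with the \pep, and suppose that $E^*$ is an $L_1$-space. Then $E$ is isometric to $\G$.
\end{proposition}

\begin{proof}
By a theorem of Lazar and Lindenstrauss \cite[\S3]{LL}, $E$ is the closure of an increasing union of subspaces $F_n$, with $F_n$ isometric to $\ell_\infty^n$. For $m\ge n$, let $K_{n,m}$ be the set of restrictions to $F_n$ of the extreme points of $\ball(F_m^*)$. Each of these extreme points extends to an extreme point of $\ball(F_{m+1}^*)$, so $K_{n,m}$ increases with $m$.

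\begin{claim}
For every $n\ge2$, the closure $K$ of $\bigcup_mK_{n,m}$ is $\ball(F_n^*)$.
\end{claim}

\begin{proof}[Proof of Claim:]
Let $a,b\in K_{n,m}$ be linearly independent. We show that $(a+b)/2\in K$. Choose a basis $(e_i)_{i\le m}$ of $F_m$, isometrically equivalent to the unit basis of $\ell_\infty^m$, such that $a$ and $b$ are the restrictions of the coordinate functionals $e_1^*$ and $e_2^*$. Let $X$ be the span of $e_1$ and $e_2$. Identifying $F_3$ with $\ell_\infty^3$, define $\gamma\in\Emb(X,E)$ and $w\in E$ by
\[
\gamma(se_1+te_2):=\big(s,t,\tfrac{s+t}2\big),\qquad w:=(0,0,1).
\]
If $|s|,|t|\le\frac12$, then $\|w+\gamma(se_1+te_2)\|=1+\frac{s+t}2$. Fix $\vep>0$. By the \pep{} and the density of $\bigcup_kF_k$, there are $m'\ge m$ and $y\in F_{m'}$ such that
\[
\Big|\,\|y+se_1+te_2\|-1-\tfrac{s+t}2\Big|\le\vep\qquad\text{for }|s|,|t|\le\tfrac12.
\]
Let $h$ be an extreme point of $\ball(F_{m'}^*)$ with $h(y)=\|y\|\ge1-\vep$. Then $h(se_1+te_2)\le\frac{s+t}2+2\vep$ for such $s,t$, and so $|h(e_i)-\frac12|\le4\vep$ for $i=1,2$. Since $\sum_{i\le m}|h(e_i)|\le1$, the restriction of $h$ to $F_m$ is within $16\vep$ of $(e_1^*+e_2^*)/2$. As $\vep$ was arbitrary, $(a+b)/2\in K$.

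Passing to limits and iterating, we see that $K$ contains the segment between any two of its points that are linearly independent. The unit sphere of $F_n^*$ is a union of simplices whose vertices are linearly independent and belong to $K_{n,n}$. So it is contained in $K$. Finally, every non-zero point of $\ball(F_n^*)$ lies on a segment between two linearly independent points of the sphere, and $K$ is closed.
\end{proof}

Now let $X\con Y$ be finite dimensional, let $\gamma\in\Emb(X,E)$ and let $\vep>0$. Choose $n\ge2$ and a linear contraction $\gamma_0:X\to F_n$ with $\|\gamma-\gamma_0\|\le\vep$. Choose $g_1,\dots,g_N\in\ball(Y^*)$ with $\max_j|g_j(y)|\ge(1+\vep)^{-1}\|y\|$ for all $y\in Y$. By the Hahn--Banach theorem there are $a_j\in\ball(E^*)$ with $a_j\circ\gamma=g_j\rest X$.

By the claim, there are $m$ and $b_1,\dots,b_N\in K_{n,m}$ such that $\|b_j-a_j\rest F_n\|\le\vep$, and $b_i\neq\pm b_j$ for $i\neq j$. Hence $F_m$ has a basis $(e_i)_{i\le m}$, isometrically equivalent to the unit basis of $\ell_\infty^m$, with $e_j^*\rest F_n=b_j$ for $j\le N$. For $N<i\le m$, let $g_i\in\ball(Y^*)$ extend $e_i^*\circ\gamma_0$. Then $Ty:=\sum_{i\le m}g_i(y)e_i$ defines $T\in\Emb_\vep(Y,E)$ with $\|T\rest X-\gamma_0\|\le2\vep$. If $P$ is a fixed projection of $Y$ onto $X$, then $T+(\gamma-T\rest X)\circ P$ extends $\gamma$ and is within $3\vep\|P\|$ of $T$. Since $\vep$ is arbitrary, $E$ has the property that defines $\G$.
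\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $E\neq\{0\}$. The \pep{} for lines gives the following: if $x,x'$ are unit vectors, $w\in E$ and $\vep>0$, then there is $w'\in E$ such that
\begin{equation}\label{lines}
\big|\,\|w'\|-\|w\|\,\big|\le\vep\qquad\text{and}\qquad\big|\,\|x'\pm w'\|-\|x\pm w\|\,\big|\le\vep.
\end{equation}

{\it a)}: Since $E$ is separable and reflexive, its unit ball has a point $x_0$ strongly exposed by some $f_0$, and its norm is Fr\'echet differentiable at some unit vector $x_1$ \cite{L63}. If $E$ is not uniformly convex, there are unit vectors $y_k$ and vectors $w_k$ with $\inf_k\|w_k\|>0$ and $\limsup_k\|y_k\pm w_k\|\le1$. By \eqref{lines}, we may assume that $y_k=x_0$ for all $k$. Then $f_0(w_k)\to0$, and strong exposure gives $x_0+w_k\to x_0$, a contradiction. Next, for every $\alpha>0$ there is $\tau>0$ such that $\|x_1+w\|+\|x_1-w\|\le2+\alpha\|w\|$ whenever $\|w\|<\tau$. By \eqref{lines}, the same holds with any unit vector in place of $x_1$. So $E$ is uniformly smooth.

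{\it b)}: By Proposition \ref{enough} and Theorem \ref{lattice}, we may assume that $E=L_1(\mu)$. Suppose that $\mu$ has an atom of finite measure, and let $x'$ be its normalized indicator function. Then $\max_\pm\|x'\pm w'\|=1+\|w'\|$ for every $w'\in E$. On the other hand, let $p,q\in E$ be disjointly supported unit vectors. Then $x:=(p+q)/2$ and $w:=(p-q)/2$ satisfy $\|x\|=\|w\|=\|x\pm w\|=1$. This contradicts \eqref{lines} for $\vep<1/2$. So $E$ is a separable $L_1$-space without atoms, and hence it is isometric to $L_1[0,1]$.

{\it c)} follows from Theorem \ref{predual} and Proposition \ref{gurarij}.
\end{proof}

We do not know whether every separable infinite dimensional reflexive space with the \pep{} is isometric to some $L_p[0,1]$. By Theorem \ref{main}, a positive answer would complete the proof of the conjecture over $\R$.

\end{document}
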